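\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cyl}{Cyl}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{Partitioning a set of varieties by the cubes of a grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take $N$ compact pieces of low-degree $k$-dimensional varieties, in general position in a ball of $\RR^n$. We construct a homeomorphism from the ball to a cube after which, for all $D$ simultaneously, every cube of side $1/D$ meets $O(N^{1+\eps}D^{k-n}+1)$ of the pieces. It follows that a bounded-degree $k$-complex with $N$ simplices, linearly embedded in $\RR^n$, can be given thickness $1$ in a ball of radius $O(N^{1/(n-k)+\eps})$ without changing its knot type. This extends the embedding theorem of Kolmogorov--Barzdin and Gromov--Guth to every positive codimension and to prescribed knot types.
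\end{abstract}

\maketitle

Guth and Katz \cite{GK} introduced polynomial partitioning for finite sets of points, and Guth \cite{G} extended it to varieties of any dimension. We say that a semialgebraic set has complexity at most $b$ if it can be described with at most $b$ polynomials of degree at most $b$.

\begin{theorem}\label{guth} (\cite{G}; see \cite{AAEZ} for the semialgebraic form) Let $\Gamma$ be a finite family of semialgebraic sets in $\RR^n$ of dimension at most $k$ and complexity at most $b$. For each $D\ge1$, some non-zero polynomial $P$ of degree at most $D$ has the property that no component of $\RR^n\setminus Z(P)$ meets more than $C(n,b)D^{k-n}|\Gamma|$ members of $\Gamma$.
\end{theorem}

The fraction $D^{k-n}$ is the one that appears when evenly distributed $k$-planes are cut by a grid of cubes of side $1/D$. So, as far as counting goes, an arbitrary family resembles an evenly distributed one. But the theorem says nothing about the shapes of the cells or how they fit together. A cell may be knotted, it may have a huge number of neighbors, and the partitions for different $D$ are unrelated.

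We show that the resemblance is a geometric fact. A single homeomorphism makes the family evenly distributed at all scales, and then the ordinary cubical grids serve as partitions.

Since there will be no exceptional set $Z(P)$, we need general position. Call a family \emph{independent} if it has the form $\{\gamma_i+v_i\}$, where the $\gamma_i$ are defined over a field $F\subset\RR$ and all the coordinates of all the vectors $v_i$ are algebraically independent over $F$. Any finite family becomes independent after arbitrarily small translations of its members. Let $B$ be the closed unit ball of $\RR^n$, and let $Q^j=[-1,1]^j$.

\begin{theorem}\label{main}
Let $0\le k<n$ and $\eps>0$. Let $\Gamma$ consist of $N$ compact semialgebraic subsets of $B$, of dimension at most $k$ and complexity at most $b$. Assume that $\Gamma$ is a union of at most $b$ independent families. Then there is a homeomorphism $\Phi:B\to Q^n$ with the following properties, where $A=A(n,b,\eps)$ and $\delta=A^{-1}N^{-\frac1{n-k}-\eps}$.
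\begin{enumerate}
\item For every $D\ge1$, each cube of side $1/D$ meets at most $A(N^{1+\eps}D^{k-n}+1)$ of the sets $\Phi(\gamma)$.
\item If several of the sets $\Phi(\gamma)$ meet one ball of radius $\delta$, then they have a common point.
\item If $M$ is any union of members of $\Gamma$, then the $\delta$-neighborhood of $\Phi(M)$ retracts onto $\Phi(M)$.
\end{enumerate}
\end{theorem}

To test the exponents, suppose that $m=n/(n-k)$ is an integer. Take $N$ generic flat $k$-discs of which every $m$ have a common point. If each cube of side $1/D$ meets at most $T$ of their images, then $D^nT^m\gtrsim N^m$, and so $T\gtrsim D^{k-n}N$. Thus (1) is sharp up to $N^\eps$. The same count for $N$ pairwise crossing coplanar segments in $\RR^3$ gives $T\gtrsim D^{-3/2}N$, so general position cannot be dropped.

Properties (2) and (3) connect partitioning with thick embeddings. Following Gromov and Guth \cite{GG}, an embedded simplicial complex has \emph{combinatorial thickness} at least $1$ if disjoint simplices are at distance at least $1$. It has \emph{retraction thickness} at least $1$ if its $1$-neighborhood retracts onto it. Kolmogorov and Barzdin \cite{KB} found the optimal radius for thick embeddings of graphs in $\RR^3$. Gromov and Guth proved that for $n\ge2k+1$, a bounded-degree $k$-complex with $N$ simplices has some embedding of combinatorial thickness $1$ in a ball of radius $O(N^{1/(n-k)+\eps})$, and that this exponent is optimal. Portnoy \cite{P} replaced $N^\eps$ by a power of $\log N$. These proofs place the complex at random, so they require $n\ge 2k+1$ and give no control of the knot type. We remove both restrictions.

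\begin{theorem}\label{thick}
Let $n>k$. Let $M$ be a $k$-dimensional simplicial complex linearly embedded in $\RR^n$, with $N$ simplices and at most $b$ simplices at each vertex. For every $\eps>0$, there is an orientation-preserving homeomorphism of $\RR^n$ which carries $M$ into a ball of radius $C(n,b,\eps)N^{\frac1{n-k}+\eps}$, and after which the combinatorial thickness and the retraction thickness are both at least $1$.
\end{theorem}

Every $k$-complex embeds linearly in $\RR^{2k+1}$. So Theorem \ref{thick} contains the upper bound of \cite{GG}, and its exponent is optimal for $n\ge2k+1$. In lower dimensions, topological embeddability would not be enough: Freedman and Krushkal \cite{FK} found $k$-complexes that embed in $\RR^{2k}$, but only with exponentially small thickness. We do not know whether the factors $N^\eps$ can be removed, and we prove no curvature bound for the images.

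Let us indicate the difficulty. It is natural to apply Theorem \ref{guth} recursively with constant degree, as Agarwal, Aronov, Ezra and Zahl \cite{AAEZ} did to build data structures. One can then cut the cells into balls by cylindrical decomposition, in the tradition of \cite{CEGS} (see \cite{AES} for recent work). Finally one would like to pack these balls into a grid, as in the divide-and-conquer layouts of graphs \cite{BL}. But packing stretches the region between the balls by a large factor, and these factors threaten to multiply from one scale to the next.

Our remedy is to push the stretched region into a skeleton of lower dimension, with the radial projections of Federer and Fleming \cite{FF}. We then carry out the same packing inside that skeleton. A point can drop to a lower skeleton only $n$ times, so it pays the large factor only $n$ times. For this to work, the faces of every dimension must be subdivided at the optimal rate, and each cell must have few faces.

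Section \ref{sectop} states the deformation theorem that does the packing. Section \ref{secoutline} outlines the argument, and Section \ref{secproof} proves Theorems \ref{main} and \ref{thick}. The deformation theorem is proved in Section \ref{secdef}.

Throughout, $C$ denotes a constant that depends only on $n$ and may change from line to line. The constants implied by $\lesssim$ may depend on $n$, $b$ and $\eps$.

\section{A deformation theorem for subdivisions}\label{sectop}

All cell complexes will be finite regular CW complexes. The \emph{order complex} $|X|\subset\RR^X$ of such a complex has a basis vector $e_c$ as a vertex for each cell $c$, and a simplex for each chain of faces. If $X'$ is $X$ or a subdivision of $X$, we write $X'_c$ for the subcomplex of $X'$ filling the closure $\bar c$. The polyhedron $|X_c|$ is a cone with apex $e_c$. Coning cell by cell gives a homeomorphism from $|X|$ to the underlying space of $X$ which carries each $|X_c|$ onto $\bar c$.

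For a map between subsets of Euclidean spaces, put
$$\Lip f=\sup_x\ \limsup_{y\to x}\frac{|f(x)-f(y)|}{|x-y|}.$$
This quantity is submultiplicative, and it can be estimated separately on the members of a finite closed cover. On a convex domain it is the usual Lipschitz constant.

Let $H\ge2$. A piecewise linear map has \emph{height at most $H$} if its domain is a finite union of simplices on which it is affine, and all coordinates of their vertices, and of the images of these vertices, are fractions with numerator and denominator at most $H$ in absolute value. When an order complex is involved, we ask that each simplex lie in one of its simplices. In dimensions at most $n$, Cramer's rule shows that such a map has $\Lip f\le H^C$, and that a composition of two such maps has height at most $H^C$. The inverse of a homeomorphism has the same height. We call a complex $X$ an \emph{$H$-ball} if there is a homeomorphism $|X|\to Q^j$ of height at most $H$.

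\begin{lemma}\label{cone}
Suppose $X'$ subdivides $X$, and $X'_c$ is an $H$-ball for every cell $c$ of $X$. Then there is a homeomorphism $u:|X|\to|X'|$ of height at most $H^C$ that carries each $|X_c|$ onto $|X'_c|$.
\end{lemma}

\begin{proof}
We induct on the skeleta. Suppose $u$ is defined on the boundary of $|X_c|$, and let $\psi:|X'_c|\to Q^j$ have height at most $H$. Extend $\psi\circ u$ conically, sending $e_c$ to $0$, and compose with $\psi^{-1}$. There are at most $n$ rounds, and each raises the height to a bounded power.
\end{proof}

If a $j$-cell is cut into $T^j$ pieces, one would hope for a map that stretches by about $T$. The next theorem achieves this except on a set which is sent to a lower skeleton.

\begin{theorem}\label{deform}
Let $X'$ subdivide a complex $X$ of dimension at most $n$, and let $2\le h\le H$ and $1\le T\le H$. Assume:
\begin{itemize}
\item $X_c$ is an $h$-ball for each cell $c$ of $X$, and $X'_e$ is an $h$-ball for each cell $e$ of $X'$;
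\item $X'_c$ is an $H$-ball for each cell $c$ of $X$;
\item each $j$-cell of $X$ contains at most $T^j$ of the $j$-cells of $X'$.
\end{itemize}
Then there is a homotopy $L^t:|X|\to|X'|$, $0\le t\le1$, which carries each $|X_c|$ into $|X'_c|$ and consists of homeomorphisms for $t<1$, with $\Lip L^1\le H^C$. Moreover, for each $j$, the part of $|X|$ corresponding to the $j$-skeleton is a union of two closed sets $G_j$ and $W_j$, where
$$\Lip (L^1|_{G_j})\le h^CT$$
and $L^1$ maps $W_j$ into the part of $|X'|$ corresponding to the $(j-1)$-skeleton.
\end{theorem}

We postpone the proof to Section \ref{secdef} and first show how the theorem is used.

\section{Outline of the proof of the main theorem}\label{secoutline}

We may assume $N\ge2$ and $\eps\le1$. It is enough to prove Theorem \ref{main} with $C\eps$ in place of $\eps$. Set
$$S=\lceil1/\eps\rceil,\qquad K=N^{\frac1{(n-k)S}}.$$
Then $K\le N^\eps$, and any fixed power of $\log N$ is $\lesssim K^\eps$.

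We will build successive subdivisions $X_0,\dots,X_S$ of $B$ which imitate grids of mesh $1,K^{-1},\dots,K^{-S}$. A $j$-cell of $X_s$ splits into roughly $K^j$ cells of $X_{s+1}$, and it meets at most about $K^{-s(n-k)}N$ members of $\Gamma$. Theorem \ref{deform} gives maps $|X_s|\to|X_{s+1}|$. At each step, a point is either stretched by about $K$, or stretched by at most $K^C$ and sent to a lower skeleton. So the first $s$ maps together stretch by at most $K^{s+C}$, and a cube of side about $K^{-s-C}$ is carried close to a single cell of $X_s$.

The subdivisions come from a tree of polynomial partitions, with two modifications. First, the degree is constant during each of the $S$ stages but increases greatly from one stage to the next. In this way the faces made earlier count as low-degree varieties for the new polynomials. Second, the regions of the tree overlap slightly, and the overlaps shrink with the depth. When one crosses a wall, the polynomials from the other side are then switched on one level at a time. This is why each cell has few faces.

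\section{Nested cell complexes}\label{secproof}

The following proposition collects what we need about the subdivisions.

\begin{prop}\label{nested}
There are regular cell complexes $X_0,\dots,X_S$ with underlying space $B$, each subdividing the previous one, with the following properties.
\begin{enumerate}
\item $X_0$ is an $O(1)$-ball. For each cell $c$ of $X_s$, $(X_s)_c$ is an $h$-ball, with $h\lesssim(\log N)^C$.
\item For each cell $c$ of $X_s$, $(X_{s+1})_c$ is an $H$-ball, with $H\lesssim K^C$.
\item Each $j$-cell of $X_s$ contains $\lesssim K^{j(1+4\eps)}$ cells of $X_{s+1}$.
\item For each cell $c$ of $X_s$, the union of the closed cells of $X_s$ that contain $c$ meets $\lesssim K^{-s(n-k)}N$ members of $\Gamma$.
\item Every $\gamma\in\Gamma$ is a subcomplex of $X_S$.
\end{enumerate}
\end{prop}

We deduce the two main theorems, and then construct the complexes.

\begin{proof}[Proof of Theorem \ref{main}]
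Theorem \ref{deform} gives maps $L^t_s:|X_s|\to|X_{s+1}|$, with $h^CT\lesssim K^{1+5\eps}$. Identify $|X_0|$ with $Q^n$ by a homeomorphism of bounded height, and put
$$F^t_s=L^t_{s-1}\circ\dots\circ L^t_0:Q^n\to|X_s|.$$
Fix $s$. For $i\le s$, let $\Lambda(j,i)$ be the value of $\Lip$ for $L^1_{s-1}\circ\dots\circ L^1_i$ restricted to the $j$-skeleton of $X_i$. Then $\Lambda(0,i)=0$, $\Lambda(j,s)\le1$, and
$$\Lambda(j,i)\lesssim\max\bigl(K^{1+5\eps}\Lambda(j,i+1),\ K^C\Lambda(j-1,i+1)\bigr).$$
When we iterate this inequality, the second term is used at most $n$ times. Since $s\eps\le2$, we get
\begin{equation}\label{lip}
\Lip F^1_s\lesssim K^{s+C}.
\end{equation}

Fix $t<1$ so that $F^t_s$ is within $1/(4(n+1))$ of $F^1_s$ for every $s$. Identify $|X_S|$ with $B$ as in Section \ref{sectop}, and let $\Phi$ be the inverse of the homeomorphism $F^t_S$. By (\ref{lip}), there are numbers $r_s\gtrsim K^{-s-C}$ such that $F^t_s(U)$ has diameter less than $1/(n+1)$ whenever $U\subset Q^n$ has diameter at most $r_s$.

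Take such a non-empty $U$. Every point of $|X_s|$ has a coordinate at least $1/(n+1)$. So there is a cell $c$ of $X_s$ such that
\begin{equation}\label{star}
\text{the $e_c$-coordinate is positive on all of $F^t_s(U)$.}
\end{equation}
Each point of $F_s^t(U)$ therefore lies in $|(X_s)_{c'}|$ for some cell $c'$ whose closure contains $c$. The remaining maps carry it into $\bar c'$. By (4), $U$ meets $\lesssim K^{-s(n-k)}N$ of the sets $\Phi(\gamma)$.

Given $D$, take the largest $s\le S$ with $\sqrt n/D\le r_s$. If $s=S$, the bound just obtained is $O(1)$. If $s<S$, then $K^{-s}\lesssim K^C/D$, and the bound is $\lesssim K^CD^{k-n}N$. If there is no such $s$, then $D\lesssim K^C$ and this last bound is trivial. This proves the first assertion of the theorem.

For the other two, take $s=S$ and $\delta\le r_S/2$, and recall that $K^S=N^{1/(n-k)}$. Suppose that $\Phi(\gamma)$ meets a ball $U$ of radius $\delta$. Since $\gamma$ is a subcomplex, the cell $c$ of (\ref{star}) lies in $\gamma$. The cell depends only on $U$, which proves the second assertion.

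Finally let $M$ be a union of members of $\Gamma$. By (\ref{star}), $F^t_S$ maps the $\delta$-neighborhood of $\Phi(M)$ in $Q^n$ to points of $|X_S|$ that have a positive $e_c$-coordinate for some $c\subset M$. The set of such points retracts onto $M$: erase the coordinates of the cells outside $M$, and normalize. A neighborhood taken in $\RR^n$ can first be projected to $Q^n$ by the nearest point map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thick}]
Scale $M$ into the interior of $B$. A sufficiently small displacement of its vertices is induced by an ambient isotopy, so we may assume that all their coordinates are algebraically independent. Divide the closed simplices into $O(1)$ classes, each consisting of disjoint simplices. Each class is an independent family: let $v_i$ be one vertex of the $i$-th simplex, and let $F$ be generated by the coordinates of the edge vectors in the class. Apply Theorem \ref{main}, extend $\Phi$ radially to $\RR^n$, dilate by $1/\delta$, and reflect if necessary.
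\end{proof}

\subsection{A tree of overlapping regions}

General position is used only in the next lemma.

\begin{lemma}\label{closure}
Let $\Gamma'\subset\Gamma$ and $D\ge1$. There is a non-zero polynomial $P$ of degree at most $D$ such that the closure of each component of $\RR^n\setminus Z(P)$ meets at most
$$C(n,b)D^{k-n}|\Gamma'|+b\tbinom{D+n}{n}$$
members of $\Gamma'$. All sufficiently small translates of $P$ have the same property.
\end{lemma}

\begin{proof}
Take $P$ from Theorem \ref{guth}. Consider one independent family $\{\gamma_i+v_i\}$, and let $F'$ be obtained from $F$ by adjoining the coefficients of $P$. Suppose that $\gamma_i+v_i$ meets the closure of a component $O$ but does not meet $O$. Then $v_i$ is on the boundary of the open set $O-\gamma_i$, which is semialgebraic over the real closure of $F'$. Hence the coordinates of $v_i$ are algebraically dependent over $F'$. The number of such indices $i$ is at most the transcendence degree of $F'$ over $F$, which is at most $\binom{D+n}n$. The last assertion holds because the members of $\Gamma'$ are compact.
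\end{proof}

Choose constants $2=D_0<D_1<\dots<D_S$, each large in terms of $n$, $b$, $\eps$ and its predecessor. In particular we require
\begin{equation}\label{Dlarge}
C(n,b)D_s^{k-n}\le D_s^{-(n-k)/(1+\eps)}\le\tfrac12\qquad(1\le s\le S).
\end{equation}
One more requirement will appear in Section \ref{seccomplexes}. Let $\ell_s$ be the least positive integer with $D_s^{\ell_s}\ge K^{1+\eps}$, and let $d_s=\ell_1+\dots+\ell_s$, with $d_0=0$.

We build a rooted tree of depth $d_S\lesssim\log N$. Each node $\nu$ carries a family $\Gamma_\nu$, and the root carries $\Gamma$. If the depth of $\nu$ is in $[d_{s-1},d_s)$, apply Lemma \ref{closure} to $\Gamma_\nu$ with degree $D_s$ to get a polynomial $P_\nu$. For each component $O$ of $\RR^n\setminus Z(P_\nu)$, give $\nu$ a \emph{thick} child, carrying the members of $\Gamma_\nu$ that meet $\bar O$. Also give $\nu$ one \emph{thin} child, carrying all of $\Gamma_\nu$. Each node has $O(1)$ children.

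As each $P_\nu$ is chosen, we translate it generically, so that any $m\le n$ of the zero sets meet in dimension at most $n-m$, and no $n+1$ of them meet. By compactness there is $a>0$ such that
\begin{equation}\label{few}
\text{for each $x\in B$, at most $n$ nodes $\nu$ have $|P_\nu(x)|\le2a$.}
\end{equation}

Each node $\nu$ has a compact \emph{region} $R_\nu$. The region of the root is $B$. If $\nu$ has depth $d\ge1$, then $R_\nu$ consists of the $x\in B$ that satisfy the following condition for every proper ancestor $\mu$ of $\nu$.
\begin{itemize}
\item If the path to $\nu$ passes from $\mu$ to the thick child for $O$, then $x\in O$ and $|P_\mu(x)|\ge a\frac d{d+1}$.
\item If it passes to the thin child, then $|P_\mu(x)|\le a\frac{d+1}d$.
\end{itemize}
Both thresholds depend on the depth of $\nu$, and they become strictly tighter as this depth grows. Therefore
\begin{equation}\label{inside}
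\text{the region of a child lies in the interior, relative to $B$, of the region of its parent.}
\end{equation}
The regions of each depth cover $B$, and any member of $\Gamma$ that meets $R_\nu$ belongs to $\Gamma_\nu$.

Discard the nodes with empty regions. By (\ref{few}), every remaining path has at most $n$ thin steps. So Lemma \ref{closure} and (\ref{Dlarge}) give
\begin{equation}\label{size}
|\Gamma_\nu|\lesssim K^{-s(n-k)}N\qquad\text{if $\nu$ has depth $d_s$.}
\end{equation}
The additive terms from the lemma contribute $O(1)$, which is absorbed because $K^{-s(n-k)}N\ge1$.

Let $A_s(x)$ be the subtree of nodes $\nu$ of depth at most $d_s$ with $x\in R_\nu$. It contains at most two children of any node $\nu$, and it contains two only if $|P_\nu(x)|\le2a$. By (\ref{few}), $A_s(x)$ has at most $n+1$ leaves, and so it has $\lesssim\log N$ nodes.

\subsection{Cylindrical cells}

We recall the stratifying families of \cite[Section 9.1]{BCR}. Start with a finite set $\PP$ of non-zero polynomials, and close it under $\partial/\partial x_n$. Take the principal subresultant coefficients, with respect to $x_n$, of all pairs. Close these under $\partial/\partial x_{n-1}$, and continue, always discarding the zero polynomial. In suitable linear coordinates, each polynomial obtained at level $i$ has a constant leading coefficient in $x_i$. The sign conditions of all these polynomials then define a cylindrical decomposition $\Cyl(\PP)$ of $\RR^n$. In this decomposition and its projections, the closure of each cell is a union of cells. Each function whose graph is a cell extends continuously to the closure of its domain.

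Coordinates that work for $\PP$ work for every $\PP'\subset\PP$, and $\Cyl(\PP)$ refines $\Cyl(\PP')$. If the degrees are $O(1)$, there are $\lesssim|\PP|^C$ cells. A $j$-cell lies in a variety of dimension at most $j$, cut out by one polynomial from each of the $n-j$ levels at which the cell is a graph. The degrees of these polynomials are bounded in terms of $n$ and the degrees in $\PP$.

Define a \emph{tower} inductively. The point $\RR^0$ is a tower. If $c'$ is a tower and $f,g$ are continuous on $\bar c'$, with $f<g$ on $c'$, then the graph of $f$ over $c'$ and the band $\{f<z<g\}$ over $c'$ are towers. The bounded cells of $\Cyl(\PP)$ are towers. So is the interior of $B$, in any linear coordinates.

The closure of a tower is a ball, and its frontier is the boundary sphere. For a graph this is immediate by induction. For a band, identify $\bar c'$ with $Q^{j-1}$ and subtract $f$. The closed band becomes
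$$W(w)=\{(x,z):x\in Q^{j-1},\ 0\le z\le w(x)\},$$
where $w$ is positive in the interior. Let $w'$ agree with $w$ on the boundary, equal $1$ at the origin, and be affine along rays from the origin. Rescaling vertical segments identifies $W(w)$ with $W(w')$, which is a cone from $(0,1/2)$ over its boundary.

Consequently, a finite partition of a compact set into towers, in which closures of cells are unions of cells, is a regular cell complex. We need a quantitative version of the argument above.

\begin{lemma}\label{ball}
Let $\PP$ have $m\ge2$ members, of degree $O(1)$. Let $X$ be a complex each of whose cells belongs to $\Cyl(\PP')$ for some $\PP'\subset\PP$, which may depend on the cell. If the underlying space of $X$ is the closure of a tower which is a union of cells, then $X$ is an $H$-ball with $H\lesssim m^C$.
\end{lemma}

\begin{proof}
First let $Y$ be the restriction of $\Cyl(\PP)$ to the closure of a tower $c$ that is a union of its cells. We prove the claim for $Y$ by induction on the ambient dimension, using the projected decompositions. Let $Y'$ be the projection of $Y$. If $c$ is a graph, then $Y$ is isomorphic to $Y'$. Suppose that $c$ is a band.

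The cells of $Y$ over a cell $\beta$ of $Y'$ alternate between graphs and bands, beginning and ending with a graph. Number them $0,1,\dots,w_\beta$ from the bottom, and send the vertex of $|Y|$ for the $i$-th of them to $(e_\beta,i)$. Extend linearly. We claim that this is a homeomorphism onto
$$\{(x,z):x\in|Y'|,\ 0\le z\le w(x)\},$$
where $w$ linearly interpolates the numbers $w_\beta$.

Indeed, a closed graph over $\beta$ goes to the graph of a function on $|Y'_\beta|$ that is affine along rays from $e_\beta$. Over each face of $\beta$, these functions have the same order and the same coincidences as the original ones. The closed region between two consecutive ones is a cone over its boundary, with apex the image of the vertex of the corresponding band. By induction on $\dim\beta$, that boundary is already the homeomorphic image of the boundary of the band. This proves the claim.

Now use the inductive hypothesis to identify $|Y'|$ with $Q^{j-1}$. We obtain $W(w)$, with $w$ piecewise linear of height $\lesssim m^C$. Form $w'$ as above, and triangulate $Q^{j-1}$ so that $w$ and $w'$ are affine on each simplex. They vanish at the same vertices. So the staircase triangulations of $W(w)$ and $W(w')$, for a common ordering of the vertices and with degenerate simplices omitted, are isomorphic. Finally, subdivide the boundary of $W(w')$ by the cones over the facets of a cube centered at $(0,1/2)$. Move each vertex radially to the boundary of this cube, and extend linearly and conically. Each of these homeomorphisms has height $\lesssim m^C$.

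For general $X$, let $Y$ be its subdivision by $\Cyl(\PP)$. We have shown that $Y$, and $Y_e$ for each cell $e$ of $X$, are $O(m^C)$-balls. Lemma \ref{cone} finishes the proof.
\end{proof}

\subsection{Constructing the complexes}\label{seccomplexes}

For a node $\nu$ of depth $d$, let $\PP_\nu$ contain the quadric defining $B$, together with
$$P_\mu\pm a\tfrac d{d+1}\quad\text{and}\quad P_\mu\pm a\tfrac{d+1}d$$
for all proper ancestors $\mu$. If $d=d_S$, also include the polynomials describing the members of $\Gamma_\nu$. There are $O(1)$ of these by (\ref{size}), so $|\PP_\nu|\lesssim\log N$. A connected set on which all of $\PP_\nu$ have constant signs is either contained in $R_\nu$ or disjoint from it.

Fix linear coordinates that work for the union of all the $\PP_\nu$. For a set $A$ of nodes, write $\PP(A)=\bigcup_{\nu\in A}\PP_\nu$. When discussing $X_s$, write $A^+$ for $A$ together with all children of its members that have depth at most $d_s$. Define
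$$c_s(x)=\text{the cell of $\Cyl(\PP(A_s(x)^+))$ that contains $x$}\qquad(x\in B).$$
The region of the root, and that of each child of a node of $A_s(x)$ up to depth $d_s$, either contains $c_s(x)$ or misses it. By induction on the depth, $A_s$ is constant on $c_s(x)$. Hence the sets $c_s(x)$ form a finite partition $X_s$ of $B$. Because $\Cyl$ is monotone, $X_{s+1}$ refines $X_s$.

Let $y$ be in the closure of $c_s(x)$. Since the regions are closed and satisfy (\ref{inside}),
\begin{equation}\label{faces}
A_s(x)\subset A_s(y)\subset A_s(x)^+.
\end{equation}
By the first inclusion, $c_s(y)$ lies in the cell of $\Cyl(\PP(A_s(x)^+))$ containing $y$, and hence in the closure of $c_s(x)$. So $X_s$ is a regular cell complex. We now check the five properties in Proposition \ref{nested}.

\emph{Property 1.} By the second inclusion in (\ref{faces}), all faces of $c_s(x)$ come from subsets of $\PP(A_s(x)^{++})$. This set has $\lesssim(\log N)^2$ members, and Lemma \ref{ball} applies. It also applies to $X_0$, which is defined by a single quadric.

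\emph{Property 3.} Let $c$ be a $j$-cell of $X_s$. We may assume $j\ge1$. Then $c$ lies in a variety $V$ of dimension at most $j$, whose complexity is bounded in terms of $n$ and $D_s$.

For $x\in c$, extend the fixed tree $A_s(x)$ from depth $d_s$ to depth $d_{s+1}$ by the following relaxed rule. From a node $\nu$, include the thick child for $O$ if $x\in O$ and $|P_\nu(x)|\ge a/2$, and include the thin child if $|P_\nu(x)|\le2a$. Call the result $\hat A(x)$. It contains $A_{s+1}(x)$, and by (\ref{few}) it has at most $n+1$ leaves.

Suppose that $\hat A(x)$ is known to some depth. Consider the polynomials $P_\nu\pm a/2$ and $P_\nu\pm2a$ for its nodes at that depth. There are at most $4(n+1)$ of them, and the next level is determined by the connected component, within $V$, of their sign condition at $x$. By the theorem of Barone and Basu \cite{BB}, the sign conditions of $4(n+1)$ polynomials of degree at most $D_{s+1}$ have at most $C(n,D_s)D_{s+1}^j$ components on $V$. Our last requirement on $D_{s+1}$ is that $C(n,D_s)\le D_{s+1}^\eps$. The number of possible trees $\hat A(x)$ is then at most
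$$D_{s+1}^{(j+\eps)\ell_{s+1}}\lesssim K^{(j+\eps)(1+\eps)}\le K^{j(1+3\eps)}.$$

Each $\hat A(x)$ has $\lesssim(\log N)^{n+1}$ subtrees containing the root, and one of them is $A_{s+1}(x)$. Each value of $A_{s+1}$ accounts for $\lesssim(\log N)^C$ cells. The logarithms are absorbed by $K^\eps$.

\emph{Property 2.} A cell $c$ of $X_s$ has $\lesssim(\log N)^C$ faces. By Property 3, $(X_{s+1})_c$ has $\lesssim K^C$ cells. Together they use $\lesssim K^C$ polynomials, so Lemma \ref{ball} applies.

\emph{Property 4.} Let $x\in c\subset\bar c'$. The cell $c'$ lies in some region $R_\nu$ of depth $d_s$. Then $\bar c'\subset R_\nu$, and so $\nu\in A_s(x)$. Thus at most $n+1$ regions of depth $d_s$ cover all the closed cells containing $c$. Now use (\ref{size}).

\emph{Property 5.} Let $x\in\gamma$, and choose $\nu\in A_S(x)$ of depth $d_S$. Then $\gamma\in\Gamma_\nu$, so the polynomials describing $\gamma$ have constant signs on $c_S(x)$. Hence the closed set $\gamma$ is a union of cells. This completes the proof of Proposition \ref{nested}.

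\section{Proof of Theorem \ref{deform}}\label{secdef}

We begin by moving the cubes of a grid onto tiny prescribed parallelepipeds. It is important that the distortion be polynomial in their number.

\begin{lemma}\label{gather}
Let $1\le j\le n$, $H\ge2$ and $1\le m\le H$. Let $p_1,\dots,p_m\in Q^j$ be at distance at least $1/H$ from the boundary, with $1/H$-separated first coordinates. Let $M_i$ be matrices with $\det M_i>0$ and $\|M_i^{\pm1}\|\le H$.

Then there are disjoint cubes $Q_i=q_i+rQ^j\subset Q^j$ with $r\ge C^{-1}m^{-1/j}$, a number $\eta$ with $H^{-C}\le\eta\le H^{-1}$, and a homeomorphism $g$ of $Q^j$ fixing the boundary, such that $\Lip g\le H^C$ and
$$g(q_i+rx)=p_i+\eta M_ix\qquad(x\in Q^j).$$
\end{lemma}

\begin{proof}
Put $q=\lceil m^{1/j}\rceil$ and $r=1/(4q\sqrt j)$. Choose the $q_i$ among the centers of the grid of $q^j$ equal subcubes. Label them so that, along each row parallel to the first axis, their order agrees with that of the first coordinates of the $p_i$.

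We first move each $q_i$ to $p_i$, by a homeomorphism that is a translation within distance $H^{-C}$ of each $q_i$. In disjoint tubes around the rows, use
$$(x_1,y)\mapsto\bigl((1-\chi(y))x_1+\chi(y)f(x_1),\,y\bigr).$$
Here $\chi$ is a cutoff equal to $1$ near the row. The map $f$ is an increasing piecewise linear homeomorphism of $[-1,1]$, which has slope $1$ near the points of the row and gives them their required first coordinates. The points now have separated first coordinates. So they lie in disjoint tubes of width about $1/H$ parallel to the second axis, and we correct their second coordinates in the same way. After $j$ rounds we are done. Each round has $\Lip\le H^C$.

It remains to precompose with a homeomorphism, supported in the disjoint balls $B(q_i,1/q)$, that sends $q_i+rx$ to $q_i+\eta M_ix$. Take $q_i$ as the origin. By polar decomposition, there is a path of matrices $M(\sigma)$, $0\le\sigma\le C\log H$, from the identity to $M_i$, with $\|M^{-1}\dot M\|\le1/2$ and $\|M\|\le H^C$. Extend it by constants to all real $\sigma$, and consider
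$$x\mapsto M\Bigl(\log\frac1{q|x|}\Bigr)x.$$
For each $y\ne0$, the quantity $e^\sigma|M(\sigma)^{-1}y|$ increases strictly from $0$ to $\infty$. So this map is a homeomorphism. It is the identity for $|x|\ge1/q$, it equals $M_i$ for $|x|\le H^{-C}$, and it has $\Lip\le H^C$. Precede it by a radial homeomorphism of the ball that contracts $Q_i$ linearly to $\eta Q^j$, where $\eta$ is a sufficiently high fixed power of $1/H$.
\end{proof}

We turn to Theorem \ref{deform}. Let $u:|X|\to|X'|$ be given by Lemma \ref{cone}. For each $j$-cell $c$ of $X$, let $\phi_c:|X_c|\to Q^j$ have height at most $h$. On $|X'_c|$ we use the chart
$$\psi_c=\phi_c\circ u^{-1},$$
which has height at most $H^C$. We will construct a deformation $\lambda^t$ of $|X'|$ and set $L^t=\lambda^t\circ u$.

\emph{A deformation of one cell.} Fix $c$, with $j\ge1$. Let $c_1,\dots,c_m$ be the $j$-cells of $X'$ in $c$, so that $m\le T^j$. Let $\phi_i:|X'_{c_i}|\to Q^j$ have height at most $h$. The embeddings $\tau_i=\psi_c\circ\phi_i^{-1}$ have height at most $H^C$, so they have at most $H^C$ affine pieces. By comparing volumes, each $\tau_i$ is affine on some cube of side $H^{-C}$ in $\frac12Q^j$.

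Choose points $z_i$ successively in the middle halves of these cubes, so that the points $p_i=\tau_i(z_i)$ have $H^{-C}$-separated first coordinates. Let $M_i$ be the derivative of $\tau_i$ at $z_i$, preceded by a coordinate reflection if its determinant is negative. Apply Lemma \ref{gather} with a large fixed power of $H$ in place of $H$. We obtain $g$, $\eta$ and cubes $Q_i$ of side at least $1/(CT)$, such that
\begin{equation}\label{similar}
\tau_i^{-1}\circ g\ \text{ is a similarity from $Q_i$ onto $z_i+\eta Q^j$.}
\end{equation}

Join the identity to $g$ by Alexander's isotopy: $g^t(x)=t\,g(x/t)$ if $\|x\|_\infty<t$, and $g^t(x)=x$ otherwise. Next, in the chart $\phi_i$, write points as $z_i+\sigma(y-z_i)$, with $y\in\partial Q^j$ and $0\le\sigma\le1$. Let $\rho^t$ replace $\sigma$ by
$$(1-t)\sigma+t\min(2\sigma/\eta,1).$$
These maps fix the boundaries of the cells $c_i$, so they combine into a self-map $\rho^t$ of $|X'_c|$. Put
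$$\kappa^t=\psi_c\circ\rho^t\circ\psi_c^{-1}\circ g^t:Q^j\to Q^j.$$
This family starts at the identity, fixes $\partial Q^j$, and consists of homeomorphisms for $t<1$. It has $\Lip\le H^C$ jointly in $(t,x)$.

In the chart $\phi_i$, the map $\rho^1$ has $\Lip\le C/\eta$, and it sends everything outside the interior of $z_i+\eta Q^j$ to the boundary. The similarity in (\ref{similar}) has ratio at most $C\eta T$. The factors of $\eta$ cancel, and we conclude that
\begin{equation}\label{core}
\Lip(\psi_c^{-1}\circ\kappa^1|_{Q_i})\le h^CT,
\end{equation}
while $\psi_c^{-1}\circ\kappa^1$ sends the complement of the cubes $Q_i$ into the $(j-1)$-skeleton of $X'$.

\emph{Combining the cells.} We define $\lambda^t$ by induction on the skeleta of $X$, starting with the identity on vertices. It will start at the identity, preserve each $|X'_c|$, consist of homeomorphisms for $t<1$, and have $\Lip\le H^C$ jointly in $(t,x)$.

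Suppose it is defined on the boundary of $|X'_c|$. Use $\psi_c$ to identify $|X'_c|$ with $Q^j$, and write $x=\sigma y$ with $y\in\partial Q^j$ and $0\le\sigma\le1$. Set
$$\lambda^t(x)=\begin{cases}\bigl(1-\frac{t(1-t)}2\bigr)\,\kappa^t\bigl(\frac x{1-t/2}\bigr),&\sigma\le1-t/2,\\[4pt]
\bigl(1-(1-t)(1-\sigma)\bigr)\,\lambda^{t-2(1-\sigma)}(y),&\sigma\ge1-t/2.\end{cases}$$
The two formulas agree when $\sigma=1-t/2$, and the second extends the given boundary values. For $t<1$, they map an inner cube and its collar homeomorphically onto another inner cube and its collar. So the inductive properties persist. The exponent in the Lipschitz bound increases only $n$ times, and hence $\Lip L^1\le H^C$.

At $t=1$, the collar is mapped into the boundary, and $\lambda^1(x)=\kappa^1(2x)$ on $\frac12Q^j$. Since $\psi_c\circ u=\phi_c$, this says that
$$L^1=\psi_c^{-1}\circ\kappa^1\circ(2\phi_c)\qquad\text{on }\phi_c^{-1}\bigl(\tfrac12Q^j\bigr).$$
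For $j\ge1$, let $G_j$ be the union of the sets $\phi_c^{-1}(\frac12Q_i)$ over all $j$-cells $c$ and all $i$. Let $W_j$ be the closure of the rest of the $j$-skeleton. By (\ref{core}) and the bound $\Lip\phi_c\le h^C$, we have $\Lip(L^1|_{G_j})\le h^CT$. The set $W_j$ is mapped into the $(j-1)$-skeleton of $X'$. For $j=0$, let $G_0$ be the whole $0$-skeleton and let $W_0$ be empty. This proves Theorem \ref{deform}.

\end{document}
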